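\documentclass[11pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\title{The distribution of the vertex number\\ of Poisson polygons}
\author{Claude}
\date{Autonomous unpublished manuscript}
\newtheorem{theorem}{Theorem}[section]
\numberwithin{equation}{section}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\D}{{\rm d}}
\newcommand{\E}{{\mathbb E}\,}
\newcommand{\Prob}{{\mathbb P}}
\newcommand{\Zc}{{\mathcal Z}}
\newcommand{\Mc}{{\mathcal M}}
\DeclareMathOperator{\Li}{Li}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\maketitle

\begin{abstract}
For the typical cell of a stationary, isotropic Poisson line tessellation, Miles found the probability of a triangle in 1964, and Tanner that of a quadrilateral in 1983. We determine the whole distribution of the vertex number. The generating function of its tail probabilities is a single integral of the square of an explicit series, which is a value of a Heun function. A similar formula holds for the zero cell, and the distributions of the perimeters follow. We deduce that all probabilities and all moments of both vertex numbers are rational linear combinations of alternating multiple zeta values, we give the probability of a pentagon in closed form, and we prove the asymptotic formulas of Hilhorst and Calka for cells with many sides.

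The starting point is valid for every directional distribution. It expresses the generating function of the vertex number by the discriminant of a Hill equation, whose coefficient is determined by the associated zonoid.
\end{abstract}

\section{Introduction}\label{sec1}

A stationary Poisson line process dissects the plane into convex polygons. Which proportion of them has $n$ vertices? This is one of the oldest questions about the model, whose study goes back to Goudsmit \cite{Gou45} and Miles \cite{Mil64}. The mean vertex number is $4$, and in the isotropic case the variance is $\pi^2/2-4$. Schneider \cite{Sch16} expressed the second moments for the typical faces of Poisson hyperplane tessellations, in all dimensions, in terms of the associated zonoid, and he showed that the variance of the vertex number is largest in the isotropic case. In this paper we pass, for two-dimensional cells and faces, from the second moment to the full distribution.

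Let $\widehat X$ be a stationary Poisson line process in $\R^2$ with intensity $\widehat\gamma>0$ and spherical directional distribution $\widehat\varphi$, which is not concentrated on a pair of antipodal points. Our terminology is that of \cite{SW08}. Let $Z$ be the typical cell of the induced mosaic and $Z_0$ its zero cell (or Crofton cell), and let $N$ and $N_0$ be their vertex numbers. In the isotropic case it is known that
\begin{eqnarray}
\Prob(N=3)&=&2-\frac{\pi^2}{6},\qquad \Prob(N_0=3)\;=\;\frac{\pi^2}{6}\,(25-36\log 2),\label{1.1}\\
\Prob(N=4)&=&\pi^2\log 2-\frac13-\frac{7\pi^2}{36}-\frac72\,\zeta(3).\label{1.2}
\end{eqnarray}
The values (\ref{1.1}) are due to Miles \cite{Mil64,Mil73}, and (\ref{1.2}) to Tanner \cite{Tan83a}, who also studied third moments \cite{Tan83b}. No further probability seems to have been found in closed form. Calka \cite{Cal03} represented $\Prob(N=n)$ and $\Prob(N_0=n)$ by multiple integrals, whose dimension grows with $n$. Numerical values have been obtained from such integrals and by simulation (e.g., \cite{CM76,MP07}). For large $n$, asymptotic formulas were found by Hilhorst and Calka \cite{HC08}, with perturbative methods of statistical physics. Bonnet, Calka and Reitzner \cite{BCR18} determined the order of the tail of the facet number, up to exponential factors, in all dimensions.

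Our first theorem holds for every directional distribution. The {\em associated zonoid} $\Pi$ of $\widehat X$ has the support function
$$ h(\Pi,x)=\frac{\widehat\gamma}{2}\int_{{\mathbb S}^1}|\langle x,u\rangle|\,\widehat\varphi(\D u),$$
and its area $V_2(\Pi)$ is the intensity $\gamma$ of the cells (\cite[(10.44)]{SW08}). We write $u(\theta)=(\cos\theta,\sin\theta)$, denote by $\mu$ the measure on $[0,2\pi)$ that corresponds to $2\widehat\gamma\widehat\varphi$, and put
$$ h(\theta):=h(\Pi,u(\theta+\pi/2)),\qquad g(\theta,\xi):=h(\theta)+i\langle \xi,u(\theta)\rangle,\quad \xi\in\R^2.$$
Let $D_n$ be the set of all $(\theta_1,\dots,\theta_n)$ with $0\le\theta_1<\dots<\theta_n<2\pi$. With the convention $\theta_{n+1}=\theta_1+2\pi$, we define
\begin{equation}\label{1.3}
\Delta(z,\xi):=2+\sum_{n=2}^\infty z^n\int_{D_n}\prod_{j=1}^n\frac{\sin(\theta_{j+1}-\theta_j)}{g(\theta_j,\xi)}\,\mu^n(\D\theta),\qquad z\in\C.
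\end{equation}
If $\mu$ has a continuous periodic density $m$, then $\Delta$ is the {\em discriminant}, that is, the trace of the monodromy matrix, of the Hill equation
\begin{equation}\label{1.4}
\psi''(\theta)+\psi(\theta)=\frac{z\,m(\theta)}{g(\theta,\xi)}\,\psi(\theta).
\end{equation}

\begin{theorem}\label{Thm1}
The vertex number of the typical cell satisfies
\begin{equation}\label{1.5}
\E z^N=z^2+\frac{1}{4\pi^2V_2(\Pi)}\int_{\R^2}\big(\Delta(z,\xi)-2\big)\,\D\xi
\end{equation}
for all $z\in\C$. The integral converges absolutely.
\end{theorem}

In the isotropic case, $\Delta-2$ turns out to be a square, up to an elementary factor. For $-1\le q\le 0$ and $j\ge 1$, let
$$ w_j:=(1+q)(1+q+\dots+q^{j-1}),$$
and define
\begin{equation}\label{1.6}
J(z,q):=1+\sum_{r=1}^\infty z^r\sum_{1=m_0<m_1<\dots<m_r}\;\prod_{j=1}^r\frac{w_{m_j-m_{j-1}}}{m_j^2-1},
\end{equation}
where the $m_j$ are integers. Since $0\le w_j\le 1$, this series is majorized by $\prod_{m\ge2}(1+|z|/(m^2-1))$ and hence is an entire function of $z$. We also need the entire function
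$$ F(z):=z+\frac{\omega}{\pi}\sin 2\pi\omega-\frac{1}{\pi^2}\sin^2\pi\omega,\qquad \omega=\sqrt{1-z}.$$
The following is our main result.

\begin{theorem}\label{Thm2}
If $\widehat X$ is isotropic, then, for all $z\in\C$,
\begin{equation}\label{1.7}
\sum_{r=0}^\infty \Prob(N\ge r+3)\,z^r=\int_{-1}^0J(z,q)^2\,\D q
\end{equation}
and
\begin{equation}\label{1.8}
\E z^{N_0}=F(z)+\pi^2z^3(z-1)\int_{-1}^0\left(\frac{1+q}{1-q}\right)^3J(z,q)^2\,\D q.
\end{equation}
\end{theorem}

This also determines the distribution of the perimeter $L_1$ of both cells. Under the condition that the cell has $n$ vertices, $\widehat\gamma L_1/\pi$ has a standard gamma distribution, with shape parameter $n-2$ for $Z$ and $n$ for $Z_0$. This is due to Miles \cite{Mil64,Mil73} and can be read off from (\ref{2.3}) below. Thus, if $B_r(q)$ denotes the coefficient of $z^r$ in $J(z,q)^2$, then
$$ \Prob\left(L_1(Z)>\frac{\pi t}{\widehat\gamma}\right)=e^{-t}\sum_{r=0}^\infty\frac{t^r}{r!}\int_{-1}^0B_r(q)\,\D q,\qquad t\ge0.$$

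Theorem \ref{Thm2} explains the constants in (\ref{1.1}) and (\ref{1.2}). An {\em alternating multiple zeta value} of weight $k$ is a convergent sum
$$ \sum_{0<n_1<\dots<n_l}\frac{\varepsilon_1^{n_1}\cdots\varepsilon_l^{n_l}}{n_1^{k_1}\cdots n_l^{k_l}}$$
with signs $\varepsilon_j\in\{1,-1\}$ and positive integers $k_j$ of sum $k$. Let $\Zc_k$ be the $\Q$-vector space spanned by $1$ and these numbers of weight at most $k$. One has $\Zc_k\Zc_l\subset\Zc_{k+l}$, $\log 2\in\Zc_1$ and $\pi^2\in\Zc_2$. As usual, $\Li_k(x)=\sum_{n\ge1}x^n/n^k$.

\begin{theorem}\label{Thm3}
If $\widehat X$ is isotropic, then
$$ \Prob(N=n)\in\Zc_{n-1},\qquad \Prob(N_0=n)\in\Zc_n\qquad\mbox{for } n\ge3,$$
and all moments $\E N^l$, $\E N_0^l$ $(l\in{\mathbb N})$ belong to $\bigcup_k\Zc_k$. In particular,
\begin{eqnarray}
\Prob(N=5)&=&\frac19-\frac{49\pi^2}{54}+\frac{8\pi^2}{3}\log2-\frac{28}{3}\,\zeta(3)+\frac{233\pi^4}{720}-\frac{8\pi^2}{3}\log^22\nonumber\\
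&&-\,\frac43\log^42-32\Li_4\left(\tfrac12\right)\;=\;0.189601\dots,\label{1.9}\\
\Prob(N_0=4)&=&\pi^2\left(8\log^22+14\log2-\frac{2\pi^2}{3}-\frac{111}{16}\right)\;=\;0.300513\dots\label{1.10}
\end{eqnarray}
\end{theorem}

The proof provides a finite procedure that yields each probability and each moment in this form. Further, since the series (\ref{1.6}) has nonnegative coefficients, it leads to a short proof of the asymptotic behaviour found in \cite{HC08}.

\begin{theorem}\label{Thm4}
If $\widehat X$ is isotropic, then, as $n\to\infty$,
$$ \Prob(N=n)\sim\frac{4}{3\pi^2n}\,\frac{(2\pi)^{2n}}{(2n)!},\qquad \Prob(N_0=n)\sim\frac{n}{3\pi^2}\,\frac{(2\pi)^{2n}}{(2n)!}.$$
\end{theorem}

We remark that these results apply to the typical $2$-face of a stationary Poisson hyperplane mosaic in $\R^d$. Given its direction, this face is distributed as the typical cell of the corresponding planar section of the mosaic (see \cite{HS11}). In the isotropic case, its vertex number therefore has the distribution (\ref{1.7}), for every $d\ge2$. Our method does not cover faces of dimension three or more.

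In Section \ref{sec2} we prove Theorem \ref{Thm1}. The description of a polygon by its angles and edge lengths is classical in this subject \cite{Mil73}, and the Fourier transformation of the closing condition is familiar from the theory of random flights. The new observation is that the resulting integrals, for all $n$ together, form the series of a Hill discriminant. Sections \ref{sec3} and \ref{sec4} contain the proofs of (\ref{1.7}) and (\ref{1.8}), and Theorems \ref{Thm3} and \ref{Thm4} are proved in the last two sections.

\section{Polygons with given normals}\label{sec2}

Let $n\ge3$. For $\theta\in D_n$ we write
$$ u_j=u(\theta_j),\quad h_j=h(\theta_j),\quad g_j=g(\theta_j,\xi),\quad s_j=\sin(\theta_{j+1}-\theta_j),\quad S(\theta)=s_1\cdots s_n.$$
We call $\theta$ {\em admissible} if $\theta_{j+1}-\theta_j<\pi$ for $j=1,\dots,n$. This means that $u_1,\dots,u_n$ are the outer normals of a convex $n$-gon. The translation classes of such $n$-gons $P$ correspond bijectively to the vectors $\ell\in(0,\infty)^n$ of edge lengths with $\sum\ell_ju_j=0$. The area of $P$ is
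\begin{equation}\label{2.1}
V_2(P)=\frac12\sum_{j<k}\ell_j\ell_k\sin(\theta_k-\theta_j).
\end{equation}
The expected number of lines of $\widehat X$ meeting the $j$th edge is $2h_j\ell_j$, and almost every line meeting $P$ meets two edges. Hence, no line meets $P$ with probability $\exp(-\sum h_j\ell_j)$.

Let $Q(\ell)$ be either the constant $1$ or the polynomial on the right side of (\ref{2.1}). Correspondingly, we write $Q(Z)=1$ or $Q(Z)=V_2(Z)$. We claim that
\begin{equation}\label{2.2}
\gamma\,\E\big[Q(Z){\bf 1}\{N=n\}\big]=\frac1{4\pi^2}\int_{\R^2}\int_{D_n}S(\theta)\,\frac{Q(g_1^{-1},\dots,g_n^{-1})}{g_1\cdots g_n}\,\mu^n(\D\theta)\,\D\xi,
\end{equation}
where the double integral converges absolutely.

The halfplanes $\{x:\langle x,u(\alpha)\rangle\le p\}$ bounded by lines of $\widehat X$ have the intensity measure $\mu(\D\alpha)\,\D p$ on $[0,2\pi)\times\R$. As the center of an $n$-gon we use the vertex $x$ common to its $n$th and its first edge. By the Slivnyak--Mecke formula (\cite[Cor. 3.2.3]{SW08}), the left side of (\ref{2.2}) is the integral of $Q(\ell)\exp(-\sum h_j\ell_j)$, with respect to $\mu^n(\D\theta)\,\D p_1\cdots\D p_n$, over all $n$-gons with center in $[0,1]^2$. For fixed admissible $\theta$, the support numbers are
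$$ p_n=\langle x,u_n\rangle,\qquad p_k=\langle x,u_k\rangle+\sum_{j<k}\ell_j\sin(\theta_k-\theta_j),\quad k=1,\dots,n-1.$$
It follows that $\D p_1\cdots\D p_n=s_ns_1\cdots s_{n-2}\,\D x\,\D\ell_1\cdots\D\ell_{n-2}$ and therefore
\begin{equation}\label{2.3}
\gamma\,\E\big[Q(Z){\bf 1}\{N=n\}\big]=\int_{\{\theta\ {\rm admissible}\}}S(\theta)\rho_\theta(0)\,\mu^n(\D\theta),
\end{equation}
where
$$ \rho_\theta(y):=\frac1{s_{n-1}}\int_{(0,\infty)^{n-2}}{\bf 1}\{\ell_{n-1}>0,\,\ell_n>0\}\,Q(\ell)\,e^{-\sum h_j\ell_j}\,\D\ell_1\cdots\D\ell_{n-2}$$
for $y\in\R^2$, with $\ell_{n-1},\ell_n$ determined by $\sum\ell_ju_j=y$. For $y=0$, these two lengths are nonzero linear forms in the other ones. By dominated convergence, $\rho_\theta$ is continuous at $0$.

For arbitrary $\theta\in D_n$, let $\nu_\theta$ be the image of the finite signed measure $Q(\ell)\exp(-\sum h_j\ell_j)\,\D\ell$ on $(0,\infty)^n$ under the map $\ell\mapsto\sum\ell_ju_j$. If $\theta$ is admissible, then $\rho_\theta$ is a density of $\nu_\theta$. Since $Q$ has degree at most one in each variable, the Fourier transform is
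$$ \widehat\nu_\theta(\xi)=\int e^{-i\langle\xi,y\rangle}\,\nu_\theta(\D y)=\frac{Q(g_1^{-1},\dots,g_n^{-1})}{g_1\cdots g_n}.$$

Suppose that $S(\theta)\ne0$, and put $f_j=(1+\langle\xi,u_j\rangle^2)^{-1/2}$, $f_{n+1}=f_1$. H\"older's inequality gives
$$ \int_{\R^2}f_1\cdots f_n\,\D\xi\le\prod_{j=1}^n\left(\int_{\R^2}(f_jf_{j+1})^{n/2}\,\D\xi\right)^{1/n}=|S(\theta)|^{-1/n}\left(\int_\R\frac{\D t}{(1+t^2)^{n/4}}\right)^2,$$
which is finite since $n\ge3$. As $h$ has a positive minimum and $|S(\theta)|\le1$, we obtain
\begin{equation}\label{2.4}
|S(\theta)|\int_{\R^2}|\widehat\nu_\theta(\xi)|\,\D\xi\le c^n,
\end{equation}
with a constant $c$ depending only on $\Pi$. In particular, $\nu_\theta$ has a continuous density, whose value at $0$ is $(2\pi)^{-2}\int\widehat\nu_\theta\,\D\xi$. If $\theta$ is admissible, this value is $\rho_\theta(0)$. If not, then $\nu_\theta$ is concentrated on a halfplane with $0$ in its boundary, and the value is zero. The tuples with $S(\theta)=0$ are not admissible, and they do not contribute to the right side of (\ref{2.2}) either. Now (\ref{2.2}) follows from (\ref{2.3}), (\ref{2.4}) and Fubini's theorem. Note that the condition of admissibility has disappeared in (\ref{2.2}).

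Let $\Delta_n(\xi)$ be the coefficient of $z^n$ in (\ref{1.3}). With $Q=1$ we have shown that
$$ \int_{\R^2}\Delta_n(\xi)\,\D\xi=4\pi^2\gamma\,\Prob(N=n),\qquad \int_{\R^2}|\Delta_n(\xi)|\,\D\xi\le\frac{(2\widehat\gamma c)^n}{n!}\qquad\mbox{for }n\ge3.$$
It remains to consider
$$ \Delta_2(\xi)=-\frac12\int_{[0,2\pi)^2}\frac{\sin^2(\theta_2-\theta_1)}{g_1g_2}\,\mu^2(\D\theta).$$
Replacing $\theta_j$ by $\theta_j+\pi$ modulo $2\pi$ preserves $\mu$ and the numerator, and it changes $g_j$ into its complex conjugate. Hence, each factor $1/g_j$ can be replaced by its real part $h_j/(h_j^2+\langle\xi,u_j\rangle^2)$, which is positive. This yields
$$ \int_{\R^2}\Delta_2(\xi)\,\D\xi=-\frac{\pi^2}{2}\int_{[0,2\pi)^2}|\sin(\theta_2-\theta_1)|\,\mu^2(\D\theta)=-4\pi^2V_2(\Pi),$$
by the formula for the area of a zonoid (\cite[(14.35)]{SW08}). Summation over $n$ completes the proof of Theorem \ref{Thm1}.

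\section{A monodromy trace}\label{sec3}

From now on, $\widehat X$ is isotropic. Since vertex numbers do not change under dilatations, we assume that $\widehat\gamma=\pi$. Then $\Pi$ is the unit disc, $h=1$, $\gamma=\pi$, and $\mu$ is Lebesgue measure. We write $\xi=\kappa u(\alpha)$ with $\kappa\ge0$ and put
$$ v(\theta):=\frac{z}{1+i\kappa\cos(\theta-\alpha)},\qquad A(\theta):=\begin{pmatrix}0&1\\ v(\theta)-1&0\end{pmatrix}.$$
Let $M(\theta)$ be the solution of $M'=AM$ with $M(0)=I$, the identity matrix. Then ${\sf M}:=M(2\pi)$ is the monodromy matrix of the equation $\psi''+\psi=v\psi$. For $v=0$, the solution is the rotation matrix $R(\theta)$ with first row $(\cos\theta,\sin\theta)$. With the standard basis vectors $e_1,e_2$, variation of constants gives
\begin{equation}\label{3.1}
M(\theta)=R(\theta)+\int_0^\theta R(\theta-\tau)\,e_2e_1^\top\, v(\tau)M(\tau)\,\D\tau.
\end{equation}
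We iterate this relation and take the trace. Since $e_1^\top R(\theta)e_2=\sin\theta$, the result is
$$ \tr{\sf M}=\Delta(z,\xi).$$
(The same argument applies to (\ref{1.4}).) The trace does not depend on the initial point of the period, and hence not on $\alpha$. In this section we take $\alpha=0$. Our equation is then a special case of Ince's equation, for which the coexistence of two periodic solutions is a classical phenomenon (\cite[Chap. 7]{MW66}). The square in (\ref{3.5}) below is an expression of this phenomenon. We derive it directly.

For $\kappa>0$, we define $q\in(-1,0)$ and $y\in(0,1)$ by
\begin{equation}\label{3.2}
\kappa=\frac{2\sqrt{-q}}{1+q},\qquad y=\frac{1+q}{1-q}=\frac1{\sqrt{1+\kappa^2}},
\end{equation}
and we substitute $t=ie^{i\theta}/\sqrt{-q}$. Then
$$ -\frac{1}{1+i\kappa\cos\theta}=w(t):=\frac{(1+q)t}{(1-t)(1-qt)}.$$
With $\vartheta=t\,\D/\D t$, the equation $\psi''+\psi=v\psi$ becomes
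\begin{equation}\label{3.3}
(\vartheta^2-1)\psi=z\,w(t)\psi.
\end{equation}
It has the four regular singular points $0,1,1/q,\infty$ and thus is of Heun's type. If $\theta$ runs through a period, then $t$ describes a positively oriented circle, which encloses $0$ and $1$, but not $1/q$. Therefore, $\Delta$ is the trace of the product of the monodromy operators around $0$ and around $1$, both acting on the space of solutions on the interval $(0,1)$. For two solutions, the Wronskian $[\psi,\chi]:=\psi\,\vartheta\chi-\chi\,\vartheta\psi$ is constant.

At $t=0$, the exponents of (\ref{3.3}) are $\pm1$, and $w(t)=\sum_{j\ge1}w_jt^j$, with the numbers $w_j$ of the introduction. The holomorphic solution $C(t)=\sum_{m\ge1}c_mt^m$ with $c_1=1$ is determined by
$$ (m^2-1)c_m=z\sum_{l=1}^{m-1}w_{m-l}\,c_l,\qquad m\ge2.$$
Iteration shows that $c_m$ is the sum of the terms of (\ref{1.6}) with $m_r=m$. Since that series converges absolutely,
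\begin{equation}\label{3.4}
J(z,q)=\lim_{t\uparrow1}C(t),
\end{equation}
locally uniformly in $z$. A second solution has the form
$$ \widetilde C(t)=t^{-1}+a_0+a_1t+\dots+\beta C(t)\log t.$$
Comparing the coefficients of $t^0$ and $t^1$ in (\ref{3.3}), we find $-a_0=zw_1$ and $2\beta=z(w_2+w_1a_0)$. Hence,
$$ \beta=\tfrac12\,z(1-z)(1+q)^2.$$
Since $[\widetilde C,C]=2$, the monodromy operator around $0$ is $I+T_0$, with
$$ T_0\psi=\pi i\beta\,[\psi,C]\,C.$$

At $t=1$, the exponents are $0$ and $1$, and $w$ has a simple pole with residue $-y$. There are solutions
$$ E(t)=(t-1)+\dots,\qquad \widetilde E(t)=1+\dots-zy\,E(t)\log(1-t),$$
where the dots stand for the higher terms of power series in $t-1$. They satisfy $[\widetilde E,E]=1$. Thus, the coefficient of $\widetilde E$ in a solution $\psi$ is $[\psi,E]=\lim_{t\uparrow1}\psi(t)$. In particular, $[C,E]=J(z,q)$ by (\ref{3.4}). The monodromy operator around $1$ is $I+T_1$, with
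$$ T_1\psi=-2\pi izy\,[\psi,E]\,E.$$
Both $T_0$ and $T_1$ have trace zero, and $\tr(T_0T_1)=2\pi^2\beta zy\,[E,C]\,[C,E]$. We conclude that
\begin{equation}\label{3.5}
\Delta(z,\xi)-2=\pi^2z^2(z-1)\,\frac{(1+q)^3}{1-q}\,J(z,q)^2.
\end{equation}

By (\ref{3.2}), we have $\kappa\,\D\kappa=-2(1-q)(1+q)^{-3}\,\D q$. Inserting (\ref{3.5}) into (\ref{1.5}) and using polar coordinates, we get
$$ \E z^N=z^2+z^2(z-1)\int_{-1}^0J(z,q)^2\,\D q.$$
For $z\ne1$, the left side of (\ref{1.7}) equals $(1-\E z^{N-2})/(1-z)$. This proves (\ref{1.7}), first for $z\ne0,1$ and then, by continuity, for all $z$.

\section{The zero cell}\label{sec4}

Up to translations, the zero cell is the area-weighted typical cell (\cite[Thm. 10.4.1]{SW08}). Hence, if $Q$ is the polynomial (\ref{2.1}), the left side of (\ref{2.2}) is $\Prob(N_0=n)$. We have to integrate the coefficients of the series
$$ \Xi(z,\xi):=\sum_{n=2}^\infty z^n\int_{D_n}\frac{S(\theta)}{g_1\cdots g_n}\cdot\frac12\sum_{j<k}\frac{\sin(\theta_k-\theta_j)}{g_jg_k}\,\D\theta.$$
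We show that, because of the rotation invariance, this can again be reduced to an integration of $\Delta$. The calculation is modelled on the properties of the two-form on connections over a circle that appears in \cite{AMM98}.

The angle $\alpha$ is now variable. We put
$$ X_\kappa(\theta):=M(\theta)^{-1}\,\partial_\kappa A(\theta)\,M(\theta),\qquad X_\alpha(\theta):=M(\theta)^{-1}\,\partial_\alpha A(\theta)\,M(\theta).$$
Here $\partial_\kappa A=(\partial_\kappa v)e_2e_1^\top$ and $\partial_\alpha A=(\partial_\alpha v)e_2e_1^\top$, and differentiation of $v$ gives
$$ \partial_\alpha v(\tau)\,\partial_\kappa v(\sigma)-\partial_\kappa v(\tau)\,\partial_\alpha v(\sigma)=-\kappa\,v(\sigma)v(\tau)\,\frac{\sin(\tau-\sigma)}{g(\sigma,\xi)g(\tau,\xi)}.$$
It follows that
\begin{equation}\label{4.1}
\kappa\,\Xi=-\frac12\tr({\sf M}W),\qquad W:=\iint\limits_{0<\sigma<\tau<2\pi}\big(X_\alpha(\tau)X_\kappa(\sigma)-X_\kappa(\tau)X_\alpha(\sigma)\big)\,\D\sigma\,\D\tau.
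\end{equation}
To see this, expand the three transfer matrices ${\sf M}M(\tau)^{-1}$, $M(\tau)M(\sigma)^{-1}$ and $M(\sigma)$ as in (\ref{3.1}). The result is the series for $\kappa\,\Xi$, with $\sigma=\theta_j$ and $\tau=\theta_k$.

Let $Y(\theta):=M(\theta)^{-1}A(\theta)M(\theta)$. From $M'=AM$ and $\partial_\alpha A=-A'$ we obtain $X_\alpha=-Y'$. Further,
$$ YX_\kappa+X_\kappa Y=(\partial_\kappa v)I,\qquad \int_0^{2\pi}X_\kappa\,\D\theta={\sf M}^{-1}\partial_\kappa{\sf M}.$$
The first relation follows from $A^2=(v-1)I$, and the second from $(M^{-1}\partial_\kappa M)'=X_\kappa$. Carrying out the integrations of $X_\alpha$ in (\ref{4.1}), we find
$$ W=\left(\int_0^{2\pi}\partial_\kappa v\,\D\theta\right)I-Y(2\pi)\,{\sf M}^{-1}\partial_\kappa{\sf M}-{\sf M}^{-1}(\partial_\kappa{\sf M})\,Y(0).$$
We have $Y(0)=A(0)$, $Y(2\pi)={\sf M}^{-1}A(0){\sf M}$ and $\int_0^{2\pi}v\,\D\theta=2\pi zy$. Hence,
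\begin{equation}\label{4.2}
\kappa\,\Xi=\partial_\kappa\tr\big(A(0){\sf M}\big)-\tr\big({\sf M}\,\partial_\kappa A(0)\big)-\pi z\Delta\,\partial_\kappa y.
\end{equation}
The matrix $M(\theta){\sf M}M(\theta)^{-1}$ is the monodromy matrix for the interval $[\theta,\theta+2\pi]$, and thus it is the matrix ${\sf M}$ that belongs to the angle $\alpha-\theta$. Therefore,
$$ \partial_\kappa\Delta=\int_0^{2\pi}\tr\big({\sf M}X_\kappa(\theta)\big)\,\D\theta=\int_0^{2\pi}\tr\big({\sf M}\,\partial_\kappa A(0)\big)\,\D\alpha.$$
Integration of (\ref{4.2}) over $\alpha$ now gives
\begin{equation}\label{4.3}
\int_0^{2\pi}\kappa\,\Xi\,\D\alpha=\partial_\kappa H-2\pi^2z\Delta\,\partial_\kappa y,\qquad H:=\int_0^{2\pi}\tr\big(A(0){\sf M}\big)\,\D\alpha-\Delta.
\end{equation}

For $\kappa=0$, the matrix $A$ is constant, with $A^2=-\omega^2I$, and ${\sf M}=\exp(2\pi A)$. This yields
$$ H|_{\kappa=0}=-4\pi\omega\sin2\pi\omega-2\cos2\pi\omega.$$
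For $\kappa\to\infty$, we have $\int_0^{2\pi}|v|\,\D\theta\to0$, and (\ref{3.1}) shows that ${\sf M}\to I$, uniformly in $\alpha$ and locally uniformly in $z$. Since $A(0)$ remains bounded and has trace zero, $H\to-2$. From (\ref{4.3}), and then from (\ref{3.5}) and $\D y=2(1-q)^{-2}\,\D q$, we obtain
\begin{eqnarray*}
\lim_{\varrho\to\infty}\frac1{4\pi^2}\int_{|\xi|\le\varrho}\Xi(z,\xi)\,\D\xi&=&\frac\omega\pi\sin2\pi\omega-\frac1{\pi^2}\sin^2\pi\omega+\frac z2\int_0^1\Delta\,\D y\\
&=&F(z)+\pi^2z^3(z-1)\int_{-1}^0y^3J(z,q)^2\,\D q,
\end{eqnarray*}
locally uniformly in $z$. By (\ref{2.2}), the coefficient of $z^n$ in this limit is $\Prob(N_0=n)$, if $n\ge3$.

It remains to see that the coefficients of $z^0,z^1,z^2$ vanish. With $\varepsilon=1-\omega=z/2+z^2/8+\dots$ we have $z=2\varepsilon-\varepsilon^2$ and hence
\begin{equation}\label{4.4}
F(z)=2\varepsilon-\varepsilon^2-(1-\varepsilon)\frac{\sin2\pi\varepsilon}{\pi}-\frac{\sin^2\pi\varepsilon}{\pi^2}=\frac{\pi^2}{6}z^3+\frac{\pi^2}{16}z^4+O(z^5).
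\end{equation}
This completes the proof of Theorem \ref{Thm2}.

For the following we restate the theorem in terms of coefficients. Let $F_n$ be the coefficient of $z^n$ in $F(z)$, and put
$$ \tau_r:=\int_{-1}^0B_r(q)\,\D q,\qquad \sigma_r:=\int_{-1}^0\left(\frac{1+q}{1-q}\right)^3B_r(q)\,\D q,\qquad\sigma_{-1}:=0.$$
Then, for $n\ge3$,
\begin{equation}\label{4.5}
\Prob(N=n)=\tau_{n-3}-\tau_{n-2},\qquad \Prob(N_0=n)=F_n+\pi^2(\sigma_{n-4}-\sigma_{n-3}).
\end{equation}

\section{Proof of Theorem \ref{Thm3}}\label{sec5}

We write $C(t)=\sum_rC_r(t)z^r$ and $J(z,q)=\sum_rJ_r(q)z^r$. By (\ref{3.3}) and (\ref{3.4}),
\begin{equation}\label{5.1}
C_0(t)=t,\qquad C_{r+1}(t)=\frac12\int_0^t\left(\frac ts-\frac st\right)w(s)C_r(s)\,\frac{\D s}{s},\qquad J_r(q)=C_r(1).
\end{equation}
These are iterated integrals of rational functions. We recall the standard facts about such integrals (see Brown \cite{Bro09} and Panzer \cite{Pan15}).

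Let $\Sigma\subset\R\setminus(0,1)$ be a finite set containing $0$ and $1$. The {\em hyperlogarithms} $G(a_1,\dots,a_k;t)$ of length $k$, with letters $a_j\in\Sigma$, are defined for $0<t<1$ by $G(\,;t)=1$ and
$$ \frac{\D}{\D t}\,G(a_1,\dots,a_k;t)=\frac{G(a_2,\dots,a_k;t)}{t-a_1},$$
where for $k\ge1$ the regularized value at $0$ is required to be zero. The {\em regularized value} at $0$ is the constant term of the expansion in powers of $t$ and $\log t$. At $1$ it is defined similarly, with $1-t$ instead of $t$, and denoted by $G(a_1,\dots,a_k;1)$. It coincides with the limit if the latter exists.

(a) Let ${\mathcal R}$ be a $\Q$-algebra containing $\Sigma$ and the inverses of the nonzero differences of its elements. Let $\Mc_r$ be the module over ${\mathcal R}[t,(t-a)^{-1}:a\in\Sigma]$ spanned by the hyperlogarithms of length at most $r$. Then $\Mc_r\Mc_s\subset\Mc_{r+s}$. By partial fractions and integration by parts, each element of $\Mc_r$ has a primitive in $\Mc_{r+1}$. The regularized value of an element of $\Mc_r$ at $0$ lies in ${\mathcal R}$, and that at $1$ is an ${\mathcal R}$-linear combination of values $G(a_1,\dots,a_k;1)$ with $k\le r$.

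(b) Each value $G(a_1,\dots,a_k;1)$ is a rational linear combination of convergent iterated integrals with the same letters in other orders. If the letters depend on a parameter, then
$$ \D G(a_1,\dots,a_k;1)=\sum_{j=1}^kG(a_1,\dots,\widehat{a_j},\dots,a_k;1)\,\big(\D\log|a_{j-1}-a_j|-\D\log|a_{j+1}-a_j|\big),$$
where $a_0=1$, $a_{k+1}=0$, the hat denotes omission, and $\D\log0$ is read as $0$.

(c) If all letters belong to $\{0,1,-1\}$, then $G(a_1,\dots,a_k;1)\in\Zc_k$.

We first apply this with $\Sigma=\{0,1,1/q\}$ and ${\mathcal R}=\Q[q,q^{-1},(1-q)^{-1}]$. By (\ref{5.1}) and (a), we have $C_r\in\Mc_r$, and $J_r$ is an ${\mathcal R}$-linear combination of values $G(a_1,\dots,a_k;1)$ with $k\le r$. We consider these values as functions of $x=-q\in(0,1)$. The logarithmic differentials in (b) are integer combinations of $\D x/x$ and $\D x/(x+1)$. For $x\to0$, a value containing the letter $1/q$ tends to zero, by the first assertion of (b) and dominated convergence. A value without this letter is a constant in $\Zc_k$. By induction on $k$, it follows that $G(a_1,\dots,a_k;1)$ is a finite sum of terms
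$$ c\cdot G(b_1,\dots,b_l;x)\qquad\mbox{with } l\le k,\quad b_j\in\{0,-1\},\quad c\in\Zc_{k-l}.$$

Now we use (a) with $\Sigma=\{0,1,-1\}$, ${\mathcal R}=\Q$ and the variable $x$. The function $B_r=\sum_sJ_sJ_{r-s}$ is a finite sum of terms $cf$ with $f\in\Mc_l$, $l\le r$, and $c\in\Zc_{r-l}$. The same holds after multiplication by $(1+q)^3/(1-q)^3$. Taking primitives and using (c), we get
$$ \tau_r,\sigma_r\in\Zc_{r+1}.$$
By (\ref{4.4}), $F_n$ is a rational linear combination of powers $\pi^{2j}$ with $0\le2j<n$. The assertions on the probabilities now follow from (\ref{4.5}).

For the moments we expand at $z=1$. There, equation (\ref{3.3}) has the rational solution $\eta(t)=(1-t)(1-qt)/t$. For general $z$, the function $\eta^2\vartheta(C/\eta)$ tends to $2$ for $t\to0$, and
$$ \vartheta\big(\eta^2\vartheta(C/\eta)\big)=(z-1)w\eta C=(z-1)(1+q)C.$$
Hence,
$$ C(t)=\eta(t)\int_0^t\left(2+(z-1)(1+q)\int_0^sC(s')\,\frac{\D s'}{s'}\right)\frac{\D s}{s\,\eta(s)^2}.$$
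This is a recursion of the same kind as (\ref{5.1}) for the Taylor coefficients of $C$ at $z=1$. The preceding argument shows that all derivatives at $z=1$ of the integrals in (\ref{1.7}) and (\ref{1.8}) belong to $\bigcup_k\Zc_k$. Those of $F$ belong to $\Q[\pi^2]$. This proves the assertion on the moments.

Finally, we carry out the first steps of the procedure. We abbreviate
$$ a=1+q,\qquad b=1-q,\qquad \Lambda=-\log(1-q),\qquad \Lambda_2=\Li_2(q),\qquad\Lambda_3=\Li_3(q),$$
$$ \Lambda_{12}=\frac12\int_0^q\log^2(1-s)\,\frac{\D s}{s}.$$
From (\ref{5.1}) we obtain
$$ C_1(t)=\frac{a}{2b}\left(\frac{1-t^2}{t}\log(1-t)-\frac{1-q^2t^2}{q^2t}\log(1-qt)-\frac bq\right)$$
and
$$ J_{r+1}=\frac a2\int_0^1\frac{(1+t)C_r(t)}{t(1-qt)}\,\D t.$$
For $r=2$, an interchange of the integrations turns the latter into $J_3=\int_0^1K(t)w(t)C_1(t)\,\D t/t$, where
$$ K(t)=\frac a4\left(\frac{a(1-q^2t^2)}{q^2t}\log\frac{1-qt}{1-q}+at\log t-\frac{(1-t)(1+qt)}{qt}\right).$$
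After decomposition into partial fractions, these integrals give
\begin{eqnarray*}
J_1&=&\frac{a}{2q^2}\,(a\Lambda-q),\\
J_2&=&\frac{a^2}{4bq^2}\Big(a(2-q^2)\Lambda_2+\tfrac12a^2b\Lambda^2-aq^2\zeta(2)-b(3+q)\Lambda+bq\Big),\\
J_3&=&\frac{a^3}{8bq^4}\Big(a^2q^2\big(4\Lambda_3+\Lambda\Lambda_2-3\zeta(2)\Lambda\big)+2a^2(\Lambda\Lambda_2-2\Lambda_{12})+\tfrac16a^3b\Lambda^3\\
&&\hspace{12mm}+\,q^3(3+5q)\zeta(2)-q(2+10q+q^2-5q^3)\Lambda_2\\
&&\hspace{12mm}-\,\tfrac12abq(1+5q)\Lambda^2+2bq(1+2q)\Lambda-bq^2\Big).
\end{eqnarray*}
Integration of $B_0=1$, $B_1=2J_1$ and $B_2=J_1^2+2J_2$ yields
$$ \tau_0=1,\qquad\tau_1=\frac{\pi^2}{6}-1,\qquad\tau_2=-\frac23+\frac{13\pi^2}{36}-\pi^2\log2+\frac72\,\zeta(3),$$
$$ \sigma_0=6\log2-4,\qquad\sigma_1=3+\frac{2\pi^2}{3}-8\log2-8\log^22.$$
With (\ref{4.4}) and (\ref{4.5}), we recover the values (\ref{1.1}) and (\ref{1.2}) of Miles and Tanner, and we obtain (\ref{1.10}).

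For the pentagons, put $\Omega_1=\Lambda_3-\zeta(2)\Lambda$ and $\Omega_2=\Lambda\Lambda_2-\Lambda_{12}$. Then $B_3=2J_3+2J_1J_2$ is given by
\begin{eqnarray*}
B_3&=&\frac{a^5}{bq^2}\,\Omega_1+\frac{a^5}{bq^4}\,\Omega_2+\frac{a^6}{6q^4}\,\Lambda^3+\frac{a^3(2+3q)}{2bq}\,\zeta(2)-\frac{a^3(2+6q-3q^3)}{2bq^3}\,\Lambda_2\\
&&-\,\frac{a^4(3+2q+3q^2)}{4q^4}\,\Lambda^2+\frac{3a^4}{2q^3}\,\Lambda-\frac{a^3}{2q^2}.
\end{eqnarray*}
We remove the multiple poles and the polynomial parts of the coefficients by partial integration, using $\Omega_1'=\Lambda_2/q-\zeta(2)/b$ and $\Omega_2'=\Lambda_2/b+\Lambda^2/(2q)$. This leaves
\begin{eqnarray*}
\tau_3&=&-\frac79+\frac{137}{18}\,\zeta(2)+\frac{77}{6}\,\zeta(3)-22\,\zeta(2)\log2\\
&&+\int_{-1}^0\left(\frac{6\Omega_1+26\Omega_2+\frac{10}{3}\Lambda^3}{q}+\frac{32(\Omega_1+\Omega_2)}{1-q}\right)\D q.
\end{eqnarray*}
Two known values of Nielsen's polylogarithms (see \cite{Koe86}) are needed here, namely
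$$ \lambda:=\int_{-1}^0\Lambda^3\,\frac{\D q}{q}=\frac{\pi^4}{15}+\frac{\pi^2}{4}\log^22-\frac14\log^42-\frac{21}{4}\,\zeta(3)\log2-6\Li_4\left(\tfrac12\right)$$
and $\int_{-1}^0\Lambda_{12}\,\D q/q=\lambda/3-\zeta(4)/8$. We find
$$ \int_{-1}^0\frac{\Omega_1}{q}\,\D q=-\frac38\,\zeta(4),\qquad\int_{-1}^0\frac{\Omega_2}{q}\,\D q=-\frac3{16}\,\zeta(4)-\frac\lambda3,$$
$$ \int_{-1}^0\frac{\Omega_1+\Omega_2}{1-q}\,\D q=\frac5{16}\,\zeta(4)+\frac34\,\zeta(2)\log^22-\frac78\,\zeta(3)\log2.$$
Inserting these values into $\Prob(N=5)=\tau_2-\tau_3$, we arrive at (\ref{1.9}). This completes the proof of Theorem \ref{Thm3}.

\section{Proof of Theorem \ref{Thm4}}\label{sec6}

For large $r$, the integrals $\tau_r$ and $\sigma_r$ are governed by the values of $q$ near $0$. At $q=0$, all $w_j$ are equal to $1$, and
$$ J(z,0)=\prod_{m=2}^\infty\left(1+\frac{z}{m^2-1}\right)=\frac{2\sin\pi\omega}{\pi\omega z}.$$
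With $d_n:=(2\pi)^{2n}/(2n)!$ we therefore have
$$ z^2(z-1)J(z,0)^2=\frac2{\pi^2}\sum_{j=1}^\infty d_j(z-1)^j,\qquad F(z)=z-\frac1{2\pi^2}\sum_{j=1}^\infty(2j-1)d_j(z-1)^j.$$
In both series, the coefficient of $z^n$ is a sum over $j\ge n$ in which the ratio of consecutive terms is $O(1/n)$, uniformly in $j$. Hence, $B_{n-3}(0)-B_{n-2}(0)\sim2d_n/\pi^2$. Since $B_r(0)\to0$ and $d_{n+1}/d_n\to0$, we obtain
\begin{equation}\label{6.1}
B_{n-3}(0)\sim\frac{2}{\pi^2}\,d_n,\qquad F_n\sim-\frac{n}{\pi^2}\,d_n.
\end{equation}

By (\ref{1.6}), $B_r(q)$ is a sum over the pairs of subsets of $\{2,3,\dots\}$ having $r$ elements in total. Choose such a pair at random, with probability proportional to the product of $(m^2-1)^{-1}$ over all its $r$ elements $m$. Let $\Gamma$ be the total number of differences $m_j-m_{j-1}$, in both sets, that exceed $1$. We have $w_1=1+q$ and
$$ (1+q)^2\le w_j\le(1+q)(1+q+q^2)\qquad\mbox{for }j\ge2,$$
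hence
\begin{equation}\label{6.2}
(1+q)^r\,\E(1+q)^\Gamma\le\frac{B_r(q)}{B_r(0)}\le(1+q)^r\,\E(1+q+q^2)^\Gamma.
\end{equation}

We show that $\Gamma/r\to1/2$ in probability. For $z>0$, consider two independent random sets, each containing the numbers $m\ge2$ independently with probabilities $\rho_m=z/(m^2-1+z)$. Under the condition that their total size is $r$, they form our random pair. We choose $z$ such that the expected total size $2\sum\rho_m$ is $r$. Comparison of the sums with integrals shows that $r\sim\pi\sqrt z$, and that each of
$$ 2\sum_{m\ge2}\rho_m(1-\rho_m),\qquad2\sum_{m\ge3}\rho_m(1-\rho_{m-1})$$
is asymptotically equal to
$$ 2\sqrt z\int_0^\infty\frac{s^2\,\D s}{(1+s^2)^2}=\frac\pi2\sqrt z\sim\frac r2.$$
The first of the two sums is the variance of the total size. By the local limit theorem for sums of independent indicator variables (see \cite{Pit97}), the condition has a probability asymptotically equal to $(\pi r)^{-1/2}$. The second sum is the unconditional expectation of $\Gamma$. Since $\Gamma$ is a sum of indicators, of which neighbouring ones exclude each other and all other pairs are independent, its unconditional variance is at most its expectation. By Chebyshev's inequality, the event $|\Gamma/r-1/2|>\delta$, with fixed $\delta>0$, has unconditional probability $O(1/r)$. Its conditional probability is therefore $O(r^{-1/2})$, which proves the claim.

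Now we put $q=-s/r$ in (\ref{6.2}). For fixed $s>0$, both bounds tend to $e^{-3s/2}$, and for $0\le s\le r$ they are at most $e^{-s}$. The additional factor in the integrand of $\sigma_r$ lies in $[0,1]$ and tends to $1$. By dominated convergence,
$$ \tau_r\sim\sigma_r\sim\frac{2}{3r}\,B_r(0).$$
Together with (\ref{4.5}) and (\ref{6.1}), this gives
$$ \Prob(N=n)\sim\tau_{n-3}\sim\frac{4}{3\pi^2n}\,d_n.$$
Since $d_{n-1}\sim n^2d_n/\pi^2$, we also have $\pi^2(\sigma_{n-4}-\sigma_{n-3})\sim4nd_n/(3\pi^2)$, and hence
$$ \Prob(N_0=n)\sim\left(\frac43-1\right)\frac{n}{\pi^2}\,d_n.$$
This completes the proof of Theorem \ref{Thm4}.

\end{document}
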